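\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbM}{{\mathbb M}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\bbW}{{\mathbb W}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\ve}{\varepsilon}
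\newcommand{\vs}{\varsigma}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Optimal diffusion approximation]{The optimal rate of almost sure diffusion approximation in averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the slow motion $X_N((n+1)/N)=X_N(n/N)+N^{-1/2}\sig(X_N(n/N))\xi(n)+N^{-1}b(X_N(n/N))$ and its continuous time counterpart, where $\xi$ is a bounded centered stationary vector process approximable by a $\phi$-mixing one. Friz and Kifer proved that $X_N$ is almost surely within $O(N^{-\del})$ of a diffusion, for some small $\del>0$. Under a weaker mixing condition, in any dimension and without commutativity or nondegeneracy assumptions, we obtain the rate $O(N^{-1/2}\log N)$. If the diffusion matrix does not vanish at the initial point, no coupling has a better rate. In particular, the sums of $\xi(n)$ satisfy the strong invariance principle with the Koml\'os--Major--Tusn\'ady error $O(\log n)$. The Brownian motion is constructed by Lindeberg replacement on the path space.
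\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

It has been known since \cite{Kha} and \cite{PK} that, if $\xi$ is a centered stationary process which mixes fast enough, solutions of
\begin{equation}\label{ode}
\frac{dX^\ve(t)}{dt}=\frac1\ve\sig(X^\ve(t))\xi(t/\ve^2)+b(X^\ve(t)),\quad t\in[0,T],
\end{equation}
converge weakly to a diffusion as $\ve\to0$. The same holds as $N\to\infty$ for the recursion
\begin{equation}\label{rec}
X_N((n+1)/N)=X_N(n/N)+N^{-1/2}\sig(X_N(n/N))\xi(n)+N^{-1}b(X_N(n/N)).
\end{equation}
Fast motions generated by dynamical systems were treated by means of rough paths in \cite{KM}, and approximations in $L^p$ were obtained in \cite{Ki1}. Friz and Kifer \cite{FK} proved an almost sure version. They constructed one Brownian motion $\cW$ such that the diffusions $\Xi_N$ driven by $N^{-1/2}\cW(N\cdot)$ satisfy $\sup_{t\le T}|X_N(t)-\Xi_N(t)|=O(N^{-\del})$ almost surely (a.s.). Kifer \cite{Ki2,Ki3} then replaced the uniform bounds of \cite{FK} by moment conditions and gave more direct proofs. In these almost sure results $\del>0$ is an unspecified small number.

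In this paper we find the true order of the error in the setup of \cite{FK}. We construct $\cW$ so that
\[
\sup_{0\le t\le T}|X_N(t)-\Xi_N(t)|=O(N^{-1/2}\log N)\quad\mbox{a.s.},
\]
and we prove a lower bound of the same order for every coupling. For (\ref{ode}) over a suspension flow the rate is $\ve\log(1/\ve)$. The assumption of \cite{FK} that the mixing and approximation coefficients are $O(n^{-4})$ is relaxed to $\sum n(\phi(n)+\rho(n))<\infty$.

When $\sig$ is constant and $b=0$ our assertion becomes the strong invariance principle with the error $O(\log n)$. For independent variables this is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, extended to vectors by Einmahl \cite{Ein} and Zaitsev \cite{Zai}. Merlev\`ede and Rio \cite{MR} proved it for bounded scalar functions of geometrically ergodic Markov chains. For other dependent sequences the errors known to us are larger: $n^{1/4+o(1)}$ by spectral methods \cite{Gou}, $o(n^{1/p})$ for Bernoulli shifts \cite{BLW,KW}, and $O(\log^2n)$ for scalar H\"older observables of quickly mixing maps \cite{CDKM}. The rate $O(\log n)$ was conjectured in \cite{CDKM} for the doubling map, and this case is contained in Theorem \ref{thm2}.

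Our construction replaces the steps of a martingale by Brownian ones, one at a time, starting from the last. The step being replaced is always followed by a Brownian motion, and the change can be absorbed in this Brownian future by an explicit displacement of size about $1/x$ at the distance $x$. The sum of all displacements is a harmonic sum, which accounts for $\log N$. To pass to diffusions we cannot use only the Lipschitz continuity of the It\^o--Lyons map, since the $p$-variation norm loses a power of $N$ and the Lipschitz constant is unbounded in $N$. We show instead that the \emph{typical} errors in the first three levels of iterated sums carry only the factor $\sqrt{\log N}$. The full logarithm then enters $X_N-\Xi_N$ through a single boundary term, which the flow does not amplify.

Several ingredients come from elsewhere. Lindeberg's method with an additional Gaussian smoothing was applied to the distribution of a martingale at a fixed time by Bolthausen \cite{Bol}. Lemma \ref{transport} is a form of the time reversal of diffusions \cite{Fo}, and logarithmic derivatives of smoothed densities were used for transport bounds in the central limit theorem in \cite{Bon,EMZ}. We use Gordin's decomposition \cite{Gor}, both for sums and, as in \cite{KKM}, for conditional variances. Section \ref{sec6} builds on Davie's approach \cite{Da1} to rough equations. Couplings of L\'evy areas were used in a different way for numerical schemes in \cite{Da2,FL}.

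The paper is organized as follows. Section \ref{sec2} contains the assumptions and the statements. In Section \ref{sec3} we construct the Brownian motion and estimate sums, and in Section \ref{sec4} we estimate iterated sums. Section \ref{sec5} brings suspensions into the same framework. The diffusion approximations are derived in Section \ref{sec6} and the lower bounds in Section \ref{sec7}.

\section{Preliminaries and main results}\label{sec2}
\subsection{Discrete time case}

Let $\xi(n)$, $n\in\bbZ$, be a stationary sequence of $e$-dimensional random vectors on $(\Omega,\cF,P)$. Let $\cF_{mn}\subset\cF$, $-\infty\le m\le n\le\infty$, be $\sig$-algebras which increase with the interval $[m,n]$. As in \cite{FK} put
\begin{align*}
\phi(n)&=\sup_m\sup\{|P(B|A)-P(B)|:\,A\in\cF_{-\infty,m},\ P(A)>0,\ B\in\cF_{m+n,\infty}\},\\
\rho(n)&=\sup_m\|\xi(m)-E(\xi(m)|\cF_{m-n,m+n})\|_\infty .
\end{align*}
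We assume that $\xi(0)$ is bounded, $E\xi(0)=0$ and
\begin{equation}\label{mix}
\sum_{n\ge1}n(\phi(n)+\rho(n))<\infty.
\end{equation}
The $d\times e$ matrix function $\sig$, with columns $\sig_1,\dots,\sig_e$, and the vector function $b$ on $\bbR^d$ belong to $C^3_b$, that is, they are bounded together with three continuous derivatives. For an $e\times e$ matrix $A$ write $\hat\sig(x)A=\sum_{i,j}A_{ij}\nabla\sig_j(x)\sig_i(x)$. Set
\[
\Gamma=\sum_{n\ge1}E(\xi(0)\otimes\xi(n)),\qquad\vs=\sum_{n\in\bbZ}E(\xi(0)\otimes\xi(n)).
\]
Let $X_N$ be given by (\ref{rec}) with $X_N(0)=x_0$ and $X_N(t)=X_N([Nt]/N)$. For a Brownian motion $W_N$ with the covariance matrix $\vs$ let $\Xi_N$ solve the It\^o equation
\begin{equation}\label{sde}
d\Xi_N=\sig(\Xi_N)dW_N+(b(\Xi_N)+\hat\sig(\Xi_N)\Gamma)dt,\qquad\Xi_N(0)=x_0.
\end{equation}
Put also
\[
S_N(t)=N^{-1/2}\sum_{0\le k<[Nt]}\xi(k),\qquad\bbS_N(t)=N^{-1}\sum_{0\le k<l<[Nt]}\xi(k)\otimes\xi(l).
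\]
By the extended probability space we mean the product of $\Omega$ with a space carrying a sequence of independent Brownian motions.

\begin{theorem}\label{thm1}
Under the above assumptions on $\xi$ there exist a constant $C_\xi$ and, on the extended probability space, a Brownian motion $\cW$ with the covariance matrix $\vs$ which have the following property. Let $W_N(t)=N^{-1/2}\cW(Nt)$. Then for all $\sig,b\in C_b^3$, $x_0\in\bbR^d$ and $T>0$,
\begin{equation}\label{main}
\limsup_{N\to\infty}\frac{\sqrt N}{\log N}\sup_{0\le t\le T}|X_N(t)-\Xi_N(t)|\le C_\xi\|\sig\|_\infty\quad\mbox{a.s.}
\end{equation}
Moreover, a.s. and uniformly in $t\in[0,T]$,
\begin{equation}\label{refined}
X_N(t)-\Xi_N(t)=\sig(X_N(t))(S_N(t)-W_N(t))+O\big(N^{-1/2}(\log N)^{7/10}\big).
\end{equation}
\end{theorem}

The corresponding statement for sums and iterated sums is the following.

\begin{theorem}\label{thm2}
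For the same $\cW$ and $C_\xi$, a.s.
\begin{equation}\label{kmt}
\limsup_{n\to\infty}\frac1{\log n}\Big|\sum_{0\le k<n}\xi(k)-\cW(n)\Big|\le C_\xi,
\end{equation}
\begin{equation}\label{iter}
\sup_{0\le t\le T}\Big|\bbS_N(t)-\int_0^tW_N\otimes dW_N-t\Gamma\Big|=O\big(N^{-1/2}\log N\sqrt{\log\log N}\big).
\end{equation}
\end{theorem}

The order in (\ref{main}) is exact in every example in which the noise acts at the initial point.

\begin{theorem}\label{thm3}
Suppose that $\sig(x_0)\vs\sig(x_0)^*\ne0$. There exists $c>0$ such that for arbitrary Brownian motions $W_N$, $N\ge1$, with the covariance matrix $\vs$, defined on the same probability space as $\xi$,
\[
\liminf_{N\to\infty}\frac{\sqrt N}{\log N}\sup_{0\le t\le T}|X_N(t)-\Xi_N(t)|\ge c\quad\mbox{a.s.}
\]
\end{theorem}

These results apply to all examples in \cite[Section 2]{FK}. Among them are H\"older vector observables of mixing subshifts of finite type, expanding maps and Axiom A diffeomorphisms with Gibbs measures. For the doubling map one takes the $\sig$-algebras generated by binary digits in the natural extension.

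\subsection{Continuous time case}

Keep the $\sig$-algebras $\cF_{mn}$. Let $\vartheta$ be an invertible $P$-preserving transformation of $\Omega$ and let $\tau$ be a roof function which is bounded and bounded away from zero. Put $\bar\tau=E\tau$. An observable of the suspension flow gives a bounded measurable process $\xi(t,\om)$, $t\ge0$, with $\xi(t+\tau(\om),\om)=\xi(t,\vartheta\om)$. Set
\[
\eta=\int_0^\tau\xi(t)dt,\quad F=\int_{0<s<t<\tau}\xi(s)\otimes\xi(t)\,ds\,dt,\quad\eta_k=\eta\circ\vartheta^k,\quad F_k=F\circ\vartheta^k.
\]
Now $\rho$ denotes the approximation coefficient of the sequence $(\tau,\eta,F)\circ\vartheta^k$. It is at most a constant times the coefficient used for suspensions in \cite{FK} (see Section 5 there). The parameters of the limit are
\begin{equation}\label{param}
\Gamma=EF_0+\sum_{n\ge1}E(\eta_0\otimes\eta_n),\qquad\vs=\sum_{n\in\bbZ}E(\eta_0\otimes\eta_n).
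\end{equation}

\begin{theorem}\label{thm4}
Suppose that $E\eta=0$ and (\ref{mix}) holds. There exist a constant $C_\xi$ and a Brownian motion $\cW$ with the covariance matrix $\vs$ on the extended probability space such that for all $\sig,b\in C^3_b$, $x_0$ and $T$,
\[
\limsup_{\ve\to0}\frac1{\ve\log(1/\ve)}\sup_{0\le t\le T}|X^\ve(t)-\Xi^\ve(t/\bar\tau)|\le C_\xi\|\sig\|_\infty\quad\mbox{a.s.}
\]
Here $X^\ve$ solves (\ref{ode}) with $X^\ve(0)=x_0$, and $\Xi^\ve$ solves (\ref{sde}) with $\ve\cW(\ve^{-2}\cdot)$ and $\bar\tau b$ in place of $W_N$ and $b$. If $\sig(x_0)\vs\sig(x_0)^*\ne0$, then for every coupling the lower limit of the same expression along $\ve=N^{-1/2}$ is positive a.s.
\end{theorem}

We take for $\Xi^\ve$ the rough path version of the solution, which is defined for all $\ve$ simultaneously.

\begin{remark}
Boundedness of $\xi$ is used throughout, so the moment conditions of \cite{Ki2,Ki3} are not covered. As in \cite{FK}, we treat the product form $\sig(x)\xi$ and not a general vector field $B(x,\xi)$. We do not claim that (\ref{mix}) or the exponent $7/10$ is optimal.
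\end{remark}

\section{Strong approximations for sums}\label{sec3}
\subsection{General lemmas}

A family of random variables is called bounded if it is bounded in $L^\infty$. For a path $Y$ we write $Y(x,y)=Y(y)-Y(x)$, and for a filtration $(\cF_k)$ we write $E_k=E(\cdot|\cF_k)$. In Sections \ref{sec3}--\ref{sec5} the letters $i,j,k,n,s,t$ denote integers, $x,y$ denote real times, and $2\le p<\infty$.

\begin{lemma}\label{gordin}
Let $z_k$, $k\ge0$, be bounded and $Z(s,t)=\sum_{s\le k<t}z_k$. Suppose that $E_sZ(s,t)$ and $Z(s,t)-E_tZ(s,t)$, $0\le s\le t$, are bounded. Then $Z(0,n)=L_n+\psi_n$, where $\psi_n$ is bounded and $L$ is a martingale with bounded increments and $L_0=0$.
\end{lemma}
\begin{proof}
The variables $E_nZ(0,t)-Z(0,n)$, $t\ge n$, are bounded. Along a subsequence $t\to\infty$ the martingales $n\mapsto E_nZ(0,t)$ therefore converge weakly in $L^2$ for every $n$. The limit is a martingale at a bounded distance from $Z(0,n)$. Subtract its initial value.
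\end{proof}

The second part of the next lemma is a version of McLeish's inequality \cite{McL}.

\begin{lemma}\label{moments}
(i) Let $m_i$ be martingale differences with $\sup_i\|m_i\|_q<\infty$ for all $q<\infty$. For ${\mathbf i}=(i_1<\dots<i_r)$, $r\le3$, let $c_{\mathbf i}$ be an $\cF_{i_1-1}$-measurable $r$-linear map of norm at most a constant $\gamma_{\mathbf i}$. Then
\[
\Big\|\sum_{\mathbf i}c_{\mathbf i}[m_{i_1},\dots,m_{i_r}]\Big\|_p\le C\Big(\sum_{\mathbf i}\gamma_{\mathbf i}^2\Big)^{1/2}.
\]
(ii) Let $(\cH_i)_{i\in\bbZ}$ be a filtration. Suppose that $\|\beta_i\|_p\le1$ and
\[
\|E(\beta_i|\cH_{i-h})\|_p+\|\beta_i-E(\beta_i|\cH_{i+h})\|_p\le h^{-3/4},\qquad h\ge1,\ 1\le i\le R.
\]
Then $\|\sum_{i\le R}\beta_i\|_p\le C\sqrt R$.
\end{lemma}
\begin{proof}
Burkholder's inequality gives $\|\sum d_i\|_p^2\le C\sum\|d_i\|_p^2$ for martingale differences $d_i$. For (i), apply it to the sum over $i_r$ and use H\"older's inequality and induction on $r$. For (ii), write $\beta_i$ as the sum of the increments of $j\mapsto E(\beta_i|\cH_j)$ over $[i-1,i+1]$, $[i+h,i+2h]$ and $[i-2h,i-h]$, $h=1,2,4,\dots$. When $i$ runs over a residue class modulo $2h$, the increments of a given type are martingale differences. Their sum over all $i$ thus has norm at most $C\sqrt{hR}\,h^{-3/4}$, which is summable over dyadic $h$.
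\end{proof}

\subsection{Reduction to martingales}

Let $\bbG=\bbR^e\oplus(\bbR^e\otimes\bbR^e)$ with the group law $(v,A)\star(v',A')=(v+v',A+v\otimes v'+A')$. The following notion covers both of our setups.

\begin{definition}\label{adm}
A bounded random sequence $\bg_k\in\bbG$, $k\ge0$, is \emph{admissible} with parameters $(\vs,\Gamma)$ if there exist a filtration, bounded martingale differences $m_k\in\operatorname{range}\vs$ and $l_k\in\bbR^e\otimes\bbR^e$, $k\ge1$, and a bounded, not necessarily adapted, sequence $\bc_k\in\bbG$ such that
\begin{equation}\label{cohom}
\bc_k\star\bg_k=(m_{k+1},l_{k+1}+\Gamma)\star\bc_{k+1}
\end{equation}
and, with $M(s,t)=\sum_{s<i\le t}m_i$,
\begin{equation}\label{var}
\sup_{0\le s\le t}\|E_s(M(s,t)^{\otimes2})-(t-s)\vs\|_\infty<\infty.
\end{equation}
\end{definition}

Put $\bbM(s,t)=\sum_{s<i<j\le t}m_i\otimes m_j+\sum_{s<i\le t}l_i$. Then (\ref{cohom}) gives
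\begin{equation}\label{cohom2}
\bc_s\star\bg_s\star\dots\star\bg_{t-1}=(M(s,t),\bbM(s,t)+(t-s)\Gamma)\star\bc_t.
\end{equation}

\begin{lemma}\label{reduction}
Let $\bg_k=(\eta_k,F_k)$, $k\in\bbZ$, be bounded and stationary with $E\eta_0=0$, and let (\ref{mix}) hold for its approximation coefficient $\rho$. Then it is admissible for $\cF_k=\cF_{-\infty,k}$ with the parameters (\ref{param}).
\end{lemma}
\begin{proof}
For bounded $f,g$ and $s\le n$ we have
\begin{equation}\label{cut}
|E_s(f\otimes g)|\le\|f-E_nf\|_\infty\|g\|_\infty+\|f\|_\infty\|E_ng\|_\infty.
\end{equation}
Note that $\rho(n')\le2\rho(n)$ for $n'\ge n$. Hence there is a nonincreasing $\theta$ with $\sum n\theta(n)<\infty$ such that for $s\le i\le j$,
\[
|\bg_i-E_j\bg_i|+|E_i\bg_j-E\bg_j|\le\theta(j-i),\quad|E_s(\eta_i\otimes\eta_j)-E(\eta_i\otimes\eta_j)|\le\theta(j-s).
\]
For the last bound use (\ref{cut}) with $n=[(i+j)/2]$ if $j-i\ge i-s$. Otherwise approximate both factors by $\cF_{[(s+i)/2],\infty}$-measurable vectors and use $\phi$-mixing. It follows that for $(S(s,t),\bbS(s,t))=\bg_s\star\dots\star\bg_{t-1}$,
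\begin{equation}\label{means}
E_s\bbS(s,t)=(t-s)\Gamma+O(1),\qquad E_s(S(s,t)^{\otimes2})=(t-s)\vs+O(1).
\end{equation}

Define the bounded sequences
\[
m_{k+1}=\sum_{j\in\bbZ}(E_{k+1}-E_k)\eta_j,\qquad\chi_k=\sum_{j<k}(\eta_j-E_k\eta_j)-\sum_{j\ge k}E_k\eta_j.
\]
Then $\chi_k+\eta_k=m_{k+1}+\chi_{k+1}$, and $|\chi_k-E_n\chi_k|\le\sum_{h>n-k}\theta(h)$ for $n\ge k$. We claim that
\begin{equation}\label{cross}
E_s(\chi_s\otimes S(s,t))=O(1),\qquad E_s(M(s,t)\otimes\chi_t)=O(1).
\end{equation}
For the first bound apply (\ref{cut}) to $\chi_s\otimes\eta_j$ with $n=[(s+j)/2]$ and sum over $j$. The second expression equals $-\sum_{s\le i<t\le j}E_s(\eta_i\otimes E_t\eta_j)+O(1)$. Each summand is at most $C\theta(j-t)$ and, by (\ref{cut}), at most $C\theta([(t-i)/2])$. So the sum is bounded. Now (\ref{var}) follows from (\ref{means}) and (\ref{cross}).

Let $z_k=F_k+\chi_k\otimes\eta_k-m_{k+1}\otimes\chi_{k+1}-\Gamma$, so that $(\chi_k,0)\star\bg_k=(m_{k+1},z_k+\Gamma)\star(\chi_{k+1},0)$. Multiplying these identities we find
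\[
Z(s,t)=\bbS(s,t)-(t-s)\Gamma+\chi_s\otimes S(s,t)-M(s,t)\otimes\chi_t-\sum_{s<i<j\le t}m_i\otimes m_j.
\]
Thus $E_sZ(s,t)$ is bounded. Also $\sum_{k<t}\|z_k-E_tz_k\|_\infty\le C\sum_h(h+1)\theta(h)$. Lemma \ref{gordin} gives (\ref{cohom}) with $l_k=L_k-L_{k-1}$ and $\bc_k=(\chi_k,\psi_k)$.

Finally, let $v\in\ker\vs$, $c(n)=E\langle v,\eta_0\rangle\langle v,\eta_n\rangle$ and $f_R(j)=(1-|j|/R)^+$. Since $\sum c(n)=0$ and $\sum|nc(n)|<\infty$,
\[
E\Big(\sum_jf_R(j)\langle v,\eta_j\rangle\Big)^2=-\frac12\sum_nc(n)\sum_j(f_R(j+n)-f_R(j))^2\to0
\]
as $R\to\infty$, the inner sum being at most $C\min(|n|,n^2/R)$. Applying $E_{k+1}-E_k$ to $\sum_jf_R(j)\langle v,\eta_j\rangle$ we get $\langle v,m_{k+1}\rangle=0$.
\end{proof}

\subsection{Construction of the Brownian motion}\label{constr}

Fix an admissible sequence. Until the end of Section \ref{sec4} we work in the range of $\vs$, in coordinates in which $\vs=\Id$. (If $\vs=0$, then $M$ and all paths constructed below vanish.) By (\ref{var}) and Lemma \ref{gordin} there are bounded adapted symmetric matrices $v_k$ such that
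\begin{equation}\label{vk}
\sum_{i\le k}(m_i^{\otimes2}-\Id)+v_k\quad\mbox{is a martingale.}
\end{equation}
Adding a constant matrix we may assume that $v_k\ge0$. Note that $\|\sum_{s<i\le t}(m_i^{\otimes2}-\Id)\|_p\le C\sqrt{t-s}$.

Let $K\ge1$ be a constant, to be fixed in Lemma \ref{local}. For a time horizon $N$ put
\[
a=\lceil K\log N\rceil,\qquad w_k(x)=a+x-k,\qquad Q_k(x)=w_k(x)\Id+v_k,\qquad V_k=Q_k(k).
\]
We take $N$ so large that $a\le N$ and $v_k\le a\,\Id$. Constants $C$ may depend on $p$, $\vs$ and the bounds in Definition \ref{adm}. Until $K$ is fixed they do not depend on $K$, and they never depend on $N$.

By a Brownian motion on $[x_0,\infty)$ with initial law $\mu$ we mean a process $Y$ with $Y(x_0)\sim\mu$ and with standard Brownian increments independent of $Y(x_0)$. Let $\varphi_Q$ be the density of the normal law $N(0,Q)$.

\begin{lemma}\label{transport}
Let $Y$ be a Brownian motion on $[x_0,\infty)$ whose initial law is a mixture of normal laws with bounded means and with covariances bounded above and below. Let $p_y$ be the density of $Y(y)$, let $Q(y)=Q(x_0)+(y-x_0)\Id$ with $Q(x_0)>0$, and put $r(y,\cdot)=\nabla\log(p_y/\varphi_{Q(y)})$ and
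\[
\Delta(x)=Q(x)\int_x^\infty Q(y)^{-1}r(y,Y(y))dy.
\]
Then $Y-\Delta$ is a Brownian motion with initial law $N(0,Q(x_0))$.
\end{lemma}
\begin{proof}
Put $s_y=\nabla\log p_y(Y(y))$. Differentiating either factor of $p_y=p_x*\varphi_{(y-x)\Id}$ we obtain, for $x<y$,
\[
E(Y(x,y)|Y(y))=-(y-x)s_y,\qquad E(s_x|Y(y))=s_y.
\]
In particular, $E|r(y,Y(y))|=O(y^{-1/2})$, so $\Delta$ is well defined. Let $\beta(x)=Y(x_0,x)+\int_{x_0}^xs_ydy$. By these identities and the Markov property, $\beta(x,y)$ has conditional mean zero given $Y|_{[y,\infty)}$. L\'evy's theorem, applied in reversed time, shows that $\beta$ is a standard Brownian motion. Since $d(Q^{-1}Y)=Q^{-1}(d\beta-r\,dx)$ and $Q^{-1}Y\to0$ at infinity,
\[
Y(x)-\Delta(x)=-Q(x)\int_x^\infty Q(y)^{-1}d\beta(y).
\]
This is a centered Gaussian process with the covariance function $Q(\min(x,x'))$.
\end{proof}

For $y\ge k+1$ define the $\cF_k$-measurable function
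\[
r_k(y,z)=\nabla_z\log\frac{E_k\varphi_{Q_{k+1}(y)}(z-m_{k+1})}{\varphi_{Q_k(y)}(z)}.
\]
It is small because, by (\ref{vk}), the two densities have the same mean and covariance. For a symmetric $3$-tensor $\kappa$ and a matrix $A$ let $\kappa[A]$ be the vector obtained by contraction.

\begin{lemma}\label{score}
There are bounded $\cF_k$-measurable symmetric $3$-tensors $\kappa_k$ such that, with $w=w_k(y)$,
\begin{gather}
|r_k(y,z)|\le C(w^{-2}+w^{-3}|z|^2),\label{r1}\\
|r_k(y,z)-\tfrac12w^{-3}\kappa_k[z^{\otimes2}-w\Id]|\le C(w^{-5/2}+w^{-4}|z|^3),\label{r2}\\
|\nabla_zr_k(y,z)|\le Cw^{-3}(1+|z|)\quad\mbox{if }|z|\le w.\label{r3}
\end{gather}
\end{lemma}
\begin{proof}
Put $m=m_{k+1}$ and $\Theta=Q_{k+1}(y)-Q_k(y)=v_{k+1}-v_k-\Id$. Both are bounded, $E_km=0$ and $E_k(m^{\otimes2}+\Theta)=0$. Let $\Pi=Q_k(y)^{-1}$, $\lambda=\Pi z$ and $J=(\Id+\Pi\Theta)^{-1}$. Then $r_k=\Pi\nabla_\lambda f(\lambda,\Pi)$, where
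\[
f(\lambda,\Pi)=\log E_k\exp\big(\langle m,J\lambda\rangle+\tfrac12\langle\lambda,\Theta J\lambda\rangle-\tfrac12\langle m,J\Pi m\rangle+\tfrac12\log\det J\big).
\]
For $|\lambda|\le1$ and small symmetric $\Pi$ the derivatives of $f$ of each order are bounded. By the two moment identities $\nabla_\lambda f$ and $\nabla^2_\lambda f$ vanish at $(0,0)$. Taylor's formula gives $|\nabla_\lambda^2f|\le C(|\lambda|+|\Pi|)$ and
\[
\nabla_\lambda f=\tfrac12\kappa_k[\lambda^{\otimes2}-\Pi]+O(|\lambda|^3+|\lambda||\Pi|+|\Pi|^2),
\]
where $\kappa_k^{ijl}=E_k(m^im^jm^l+m^i\Theta^{jl}+m^j\Theta^{il}+m^l\Theta^{ij})$. For $|\lambda|>1$ we have $|\nabla_\lambda f|\le C|\lambda|$, since $\nabla_\lambda f$ is a weighted average of gradients of the exponent. It remains to use $|\Pi|\le1/w$ and $\Pi=w^{-1}\Id+O(w^{-2})$.
\end{proof}

Take a standard Brownian motion $B$ and a standard normal vector $\zeta$, independent of each other and of the original probability space. Put $\cG_n=\cF_n\vee\sig(B|_{[0,n]})$ for $0\le n\le N$, $\cG_n=\cG_0$ for $n<0$ and $\cG_n=\cF_N\vee\sig(B,\zeta)$ for $n>N$. Until the end of Section \ref{third}, $E_n$ means $E(\cdot|\cG_n)$.

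We define paths $Y_k$ on $[k,\infty)$ for $k=N,N-1,\dots,0$. Let $Y_N(x)=V_N^{1/2}\zeta+B(N,x)$. Given $Y_{k+1}$, put for $x\ge k+1$
\begin{gather}
\hat Y_k(x)=m_{k+1}+Y_{k+1}(x),\qquad r_k(x)=r_k(x,\hat Y_k(x)),\nonumber\\
\Delta_k(x)=Q_k(x)\int_x^\infty Q_k(y)^{-1}r_k(y)dy,\qquad Y_k(x)=\hat Y_k(x)-\Delta_k(x),\label{step}
\end{gather}
and for $k\le x\le k+1$ put
\begin{equation}\label{bridge}
Y_k(x)=Q_k(x)\Big(Q_k(k+1)^{-1}Y_k(k+1)-\int_x^{k+1}Q_k(y)^{-1}dB(y)\Big).
\end{equation}
We claim that \emph{given $\cG_k$, the path $Y_k$ is a Brownian motion with initial law $N(0,V_k)$.} This is clear for $k=N$. If it holds for $k+1$, then Lemma \ref{transport} applies to $\hat Y_k$ conditionally on $\cG_k$ and gives the required law of $Y_k$ on $[k+1,\infty)$. The increments of $B$ on $[k,k+1]$ are independent of $\cG_k$ and this part of $Y_k$ together. Hence (\ref{bridge}) extends it to a Gaussian process with the covariance function $Q_k(\min(x,x'))$, and the claim follows.

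In particular,
\[
W(x)=Y_0(x)-Y_0(0)
\]
is a standard Brownian motion independent of $\cF_0$. For $0\le s\le t\le N$ put $H_{s,t}=\sum_{s\le k<t}\Delta_k$. Then
\begin{equation}\label{tele}
M(s,t)+Y_t=Y_s+H_{s,t}\quad\mbox{on }[t,\infty),
\end{equation}
and so
\begin{equation}\label{error}
M(0,t)-W(t)=H_{0,t}(t)+Y_0(0)-Y_t(t).
\end{equation}
Since $\Delta_k'=Q_k^{-1}\Delta_k-r_k$, we obtain from (\ref{r1}), with $w=w_k(x)$,
\begin{equation}\label{basic}
\begin{gathered}
\|Y_k(x)\|_p+\|\hat Y_k(x)\|_p\le Cw^{1/2},\qquad\|\Delta_k(x)\|_p\le Cw^{-1},\\
\|r_k(x)\|_p+\|\Delta_k'(x)\|_p\le Cw^{-2}.
\end{gathered}
\end{equation}
Gaussian tail bounds, summed over $k$ and over unit intervals, give an event $\Omega_N$ with $P(\Omega_N)\ge1-N^{-2000}$ on which
\begin{equation}\label{good}
|Y_k(y)|,\ |\hat Y_k(y)|\le C\big(w_k(y)\log(N+y)\big)^{1/2}\quad\mbox{for all $k$ and $y$.}
\end{equation}

\subsection{Estimates in the supremum norm}

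\begin{proposition}\label{sup}
$P\{\max_{0\le t\le N}|M(0,t)-W(t)|>Ca\}\le N^{-1}$.
\end{proposition}
\begin{proof}
We argue on $\Omega_N$. By (\ref{r1}) and (\ref{step}), $|\Delta_i'(y)|\le Cw_i(y)^{-2}\log(N+y)$. Write $w=w_k(y)$ and note that $\log(N+y)\le Ca(1+\log(w/a))$. Summation over $i\le k$ gives $|H'_{0,k+1}(y)|\le Caw^{-1}(1+\log(w/a))$. By (\ref{tele}) the increments of $\hat Y_k$ are those of $W+H_{0,k+1}$, and $|\hat Y_k(k+1)|\le Ca$. Hence
\[
|\hat Y_k(y)|\le|W(k+1,y)|+Ca(w/a)^{1/4}.
\]
Insert this in (\ref{r1}) and (\ref{step}). We get
\[
|H_{0,t}(t)|\le C\sum_{k<t}\big(w_k(t)^{-1}+a^{3/2}w_k(t)^{-3/2}\big)+C\cQ_t(W)\le Ca+C\cQ_t(W),
\]
where
\[
\cQ_t(h)=\sum_{0\le k<t}\int_t^\infty w_k(y)^{-3}|h(k+1,y)|^2dy.
\]
Now $E\cQ_t(W)\le C\log N$. For absolutely continuous $h$, Hardy's inequalities give
\[
\cQ_t(h)\le C\sum_{k<t}\frac{|h(k+1,t)|^2}{(t-k)^2}+C\int_t^\infty\frac{|h(t,y)|^2}{(y-t)^2}dy\le C_1\int_0^\infty|h'|^2.
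\]
So $\cQ_t(W)=\sum\mu_i\zeta_i^2$ with independent standard normal $\zeta_i$, $0\le\mu_i\le C_1$ and $\sum\mu_i\le C\log N$. Therefore $E\exp(\cQ_t(W)/4C_1)\le N^C$. Markov's inequality and a union bound over $t$, together with (\ref{error}) and (\ref{good}), finish the proof.
\end{proof}

\subsection{Moment estimates}

The original $m_j$ with $j>N$ play no role in the construction. Until the end of Section \ref{third} we redefine them as $m_j=B(j-1,j)$, which keeps them martingale differences. Apply (\ref{tele}) with $s=k$, $t=\min([y],N)$ and use $\|H_{k,t}(y)\|_p\le C\log(w/a)$, where again $w=w_k(y)$. This gives
\begin{equation}\label{YM}
\|Y_k(y)-M(k,[y])\|_p+\|\hat Y_k(y)-M(k,[y])\|_p\le C(aw)^{1/4}.
\end{equation}
By (\ref{r2}) and (\ref{vk}) it follows that
\begin{equation}\label{rbar}
\|r_k(y)-\bar r_k(y)\|_p\le Cw^{-2}(a/w)^{1/4},\qquad\bar r_k(y)=w^{-3}\sum_{k<i<j\le y}\kappa_k[m_i\otimes m_j].
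\end{equation}

\begin{proposition}\label{level1}
For $0\le s\le t\le N$,
\[
\|H_{s,t}(t)\|_p+\|M(0,t)-W(t)\|_p\le C\sqrt a.
\]
\end{proposition}
\begin{proof}
By (\ref{error}) it suffices to estimate $H_{s,t}(t)$. Replacing $r_k$ by $\bar r_k$ in its definition costs at most $C\sum_{k<t}a^{1/4}w_k(t)^{-5/4}\le C$ in $L^p$. What remains is $\sum_{i<j}c_{ij}[m_i,m_j]$ with $\cF_{\min(i,t)-1}$-measurable coefficients. With $h=\max(t,j)-\min(i,t)$,
\[
|c_{ij}|\le C\sum_{0\le k<\min(i,t)}w_k(\max(t,j))^{-2}\le C\min(h^{-1},Nh^{-2}).
\]
Each value $h\ge1$ comes from at most $3h$ pairs $i<j$. So the squares of these bounds sum to at most $C\log N$, and Lemma \ref{moments}(i) applies.
\end{proof}

\section{Strong approximations for iterated sums}\label{sec4}
\subsection{Dependence on the future}

The process $W$ is not adapted to $(\cG_n)$. To obtain cancellations we show that its increments depend only weakly on the distant future. Fix $n\le N$. The paths $Y_k$, $k\le n$, are obtained from $Y_n$ by $\cG_n$-measurable maps. Apply the same maps to a copy $Y_n^*$ of $Y_n$, conditionally independent given $\cG_n$. For a functional $U$ of these paths and of $\cG_n$ write $\del U=U-U^*$. By Jensen's inequality,
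\begin{equation}\label{jensen}
\|U-E_nU\|_p\le\|\del U\|_p.
\end{equation}
Put $z_k=\del Y_k(k)$ and $u(x)=a+n-x$, so that $w_k(x)+u(x)\ge u(k)=w_k(n)$.

\begin{lemma}\label{local}
If $K$ is large enough, then the following bounds hold in $L^{160}$ for $0\le k\le x\le n$, whenever their left hand sides are defined:
\begin{gather}
\|(\del Y_k)'(x)\|\le\frac{C\sqrt a}{u(x)},\qquad\|\del\Delta_k(k+1)\|+\|z_{k+1}-z_k\|\le\frac{C\sqrt a}{u(k)},\label{loc1}\\
\|\del Y_k(x)\|\le\frac{C\sqrt a\,w_k(x)}{\sqrt{u(k)u(x)}},\qquad\|\del r_k(x)\|\le\frac{Ca\,w_k(x)^{-3/2}}{\sqrt{u(k)u(x)}}.\label{loc2}
\end{gather}
\end{lemma}
\begin{proof}
By (\ref{step}) and (\ref{bridge}), $\del Y_k$ is continuous and piecewise $C^1$ on $[k,n]$, and
\begin{gather}
(\del Y_k)'(x)=V_j^{-1}z_j-\sum_{k\le i<j}\del\Delta_i'(x),\qquad k\le j<x<j+1\le n,\label{slope}\\
z_k=V_k(V_k+\Id)^{-1}\big(z_{k+1}-\del\Delta_k(k+1)\big).\label{zrec}
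\end{gather}
Let $G$ be the event that (\ref{good}) holds for both families of paths. Every quantity in the lemma has $L^{320}$ norm at most $CN$. So the complement of $G$ contributes at most $CN^{-5}$, which is less than all the claimed bounds. In the rest of the proof $\|U\|$ means $\|U1_G\|_{160}$.

Let $\Lambda<\infty$ be the least number such that $\|z_k\|\le\Lambda a/u(k)$ and $\|(\del Y_k)'(x)\|\le\Lambda/u(x)$ for all $k\le x\le n$. Since $\log(A/A')\le(A-A')/\sqrt{AA'}$ for $A\ge A'>0$, integration gives
\[
\|\del Y_k(y)\|\le\Lambda w_k(y)(u(k)u(y))^{-1/2}.
\]
On $G$ and for $y\le n$, both $|\hat Y_k(y)|$ and $|\hat Y^*_k(y)|$ are at most $CK^{-1/2}(aw_k(y))^{1/2}$, which is less than $w_k(y)$ for large $K$. Put $\Lambda_1=K^{-1/2}\Lambda$. As $\del\hat Y_k=\del Y_{k+1}$, (\ref{r3}) yields
\[
\|\del r_k(y)\|\le C\Lambda_1\sqrt a\,w_k(y)^{-3/2}(u(k)u(y))^{-1/2},\qquad k+1\le y\le n.
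\]
For $y>n$ we use $\|\del r_k(y)\|\le Cw_k(y)^{-2}$. Splitting according to whether $u(y)\ge u(k)/2$ or $w_k(y)\ge u(k)/2$ we see that $\int_x^nw_k(y)^{-5/2}u(y)^{-1/2}dy\le Cw_k(x)^{-3/2}u(k)^{-1/2}$. Hence, for $k+1\le x\le n$,
\[
w_k(x)^{-1}\|\del\Delta_k(x)\|+\|\del\Delta_k'(x)\|\le C\Lambda_1\sqrt a\,w_k(x)^{-3/2}u(x)^{-1}+Cu(k)^{-2}.
\]
It follows that
\[
\sum_{i\le x-1}\|\del\Delta'_i(x)\|\le\frac{C(\Lambda_1+1)}{u(x)},\qquad\|\del\Delta_k(k+1)\|\le\frac{C(\Lambda_1+1)}{u(k)}.
\]
The matrix in (\ref{zrec}) has norm at most $\exp(-1/(3a))$. Also $\|z_n\|\le C\sqrt a$ and $u(k)/u(i)\le1+(i-k)/a$ for $k\le i\le n$. Iteration of (\ref{zrec}) therefore gives $\|z_k\|\le C(\sqrt a+\Lambda_1)a/u(k)$. Together with (\ref{slope}) this shows that $\Lambda\le C(\sqrt a+K^{-1/2}\Lambda)$ with $C$ independent of $K$. For large $K$ we get $\Lambda\le C\sqrt a$. All the assertions follow, since $z_{k+1}=\del Y_k(k+1)+\del\Delta_k(k+1)$.
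\end{proof}

From now on $K$ is fixed.

\subsection{The second level}

Let $\bbW(x,y)=\int_x^yW(x,\cdot)\otimes dW$ be the It\^o integral.

\begin{proposition}\label{level2}
For $0\le s\le t\le N$, $\ \|\bbM(s,t)-\bbW(s,t)\|_{80}\le C\sqrt{a(t-s)}$.
\end{proposition}
\begin{proof}
In this proof $O(\cdot)$ refers to the $L^{80}$ norm. Both terms are $O(t-s)$, which suffices when $t-s\le a$. So it is enough to obtain the bound $O(\nu)$ with $\nu=(a(a+t-s))^{1/2}$. The sum of the $l_i$ is $O(\sqrt{t-s})$. The symmetric parts of the remaining terms are $\frac12(M(s,t)^{\otimes2}-\sum m_i^{\otimes2})$ and $\frac12(W(s,t)^{\otimes2}-(t-s)\Id)$, and they differ by $O(\nu)$ by Proposition \ref{level1}. Write $v\wedge v'=v\otimes v'-v'\otimes v$. It remains to compare
\[
\cA(s,t)=\sum_{s<i<j\le t}m_i\wedge m_j\quad\mbox{with}\quad\cA^W(s,t)=\int_s^tW(s,\cdot)\wedge dW.
\]
The stochastic integrals below are a.s. limits of dyadic Riemann sums, so they do not depend on a filtration. If $\hat Y=Y+h$ with Lipschitz $h$, then
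\begin{equation}\label{transl}
\int_x^y\hat Y\wedge d\hat Y-\int_x^yY\wedge dY=[h\wedge Y]_x^y+\int_x^y(Y+\hat Y)\wedge h'.
\end{equation}

{\bf Step 1. An additive version of the error.} Put
\[
\alpha(s,t)=\lim_{y\to\infty}\Big(\cA(s,t)+M(s,t)\wedge Y_t(y)+\int_t^yY_t\wedge dY_t-\int_s^yY_s\wedge dY_s\Big).
\]
By (\ref{tele}), (\ref{basic}) and (\ref{transl}) the limit exists in every $L^p$ and, with $\tilde Y=Y_s+M(s,t)+Y_t$,
\begin{equation}\label{alpha}
\begin{split}
\alpha(s,t)=\cA(s,t)&+M(s,t)\wedge Y_t(t)-\int_s^tY_s\wedge dY_s\\
&-H_{s,t}(t)\wedge Y_s(t)+\int_t^\infty\tilde Y\wedge H_{s,t}'.
\end{split}
\end{equation}
The definition shows that $E_s\alpha(s,t)=0$. It also shows that $\alpha(s,t)=\alpha(s,k)+\alpha(k,t)$ for $s\le k\le t$, because before passing to the limit the two sides differ by $M(s,k)\wedge H_{k,t}(y)$, which tends to zero. We claim that
\begin{equation}\label{alphaA}
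\alpha(s,t)=\cA(s,t)-\cA^W(s,t)+O(\nu).
\end{equation}
The second and fourth terms in (\ref{alpha}) are $O(\nu)$ by (\ref{basic}) and Proposition \ref{level1}. The last one equals $-\tilde Y(t)\wedge H_{s,t}(t)+\int_t^\infty\tilde Y(t,x)\wedge H'_{s,t}(x)dx$. It is $O(\nu)$ because $\|H'_{s,t}(x)\|_p\le C\min((x-t)^{-1},(t-s)(x-t)^{-2})$. For the third term apply (\ref{transl}) to $Y_s=W(s,\cdot)+h$, where $h=Y_s(s)+H_{0,s}-H_{0,s}(s)$. Here $\|h'(x)\|_p\le C/w_s(x)$. Also $\|h(s)\|_p+\|h(t)\|_p\le C\sqrt a$, since $H_{0,s}(t)=H_{0,t}(t)-H_{s,t}(t)$. This proves (\ref{alphaA}).

{\bf Step 2. The leading term.} Let $\tilde Y_k=Y_k+\hat Y_k$. By (\ref{alpha}), (\ref{step}) and Fubini's theorem, $\alpha(k,k+1)=\gamma_k+\int_{k+1}^\infty f_k(y)dy$, where
\begin{align*}
\gamma_k&=m_{k+1}\wedge Y_{k+1}(k+1)-\int_k^{k+1}Y_k\wedge dY_k-\Delta_k(k+1)\wedge Y_k(k+1),\\
f_k(y)&=\Big(\int_{k+1}^y\tilde Y_k(x)dx\Big)\wedge Q_k(y)^{-1}r_k(y)-\tilde Y_k(y)\wedge r_k(y).
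\end{align*}
With $w=w_k(y)$ we have $f_k(y)=O(w^{-3/2})$. We claim that
\begin{equation}\label{fbar}
\begin{gathered}
f_k(y)=\bar f_k(y)+O\big(w^{-3/2}(a/w)^{1/4}\big),\\
\bar f_k(y)=-w^{-4}\sum w_k(h)\,m_h\wedge\kappa_k[m_i\otimes m_j],
\end{gathered}
\end{equation}
where the sum is over ordered triples of distinct integers $h,i,j\in(k,y]$. Indeed, by (\ref{YM}) and (\ref{rbar}) we may replace $\tilde Y_k(x)$, $Q_k(y)$ and $r_k(y)$ by $2M(k,[x])$, $w\Id$ and $\bar r_k(y)$. Since
\[
w^{-1}\int_{k+1}^yM(k,[x])dx-M(k,[y])=-w^{-1}\sum_{k<h\le y}w_k(h)m_h,
\]
this gives the same sum under the sole restriction $i\ne j$. The terms with $h\in\{i,j\}$ add up to
\[
-2w^{-4}\sum_hw_k(h)\,m_h\wedge\kappa_k[m_h\otimes M(k,[y])]+O(w^{-2}).
\]
The last sum is a bilinear function of $\sum_hw_k(h)m_h^{\otimes2}$ and $M(k,[y])$. It vanishes when its first argument is a multiple of $\Id$, because $\kappa_k$ is symmetric. By (\ref{vk}) and summation by parts, $\|\sum_hw_k(h)(m_h^{\otimes2}-\Id)\|_p\le Cw^{3/2}$. So these terms are $O(w^{-2})$, and (\ref{fbar}) follows.

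For $s\le k<t$ put
\[
\bar\alpha_k=\int_{k+1}^t\bar f_k,\qquad\pi_k=\int_t^\infty f_k,\qquad\beta_k=\alpha(k,k+1)-\bar\alpha_k-\pi_k+E_k\pi_k.
\]
Then $E_k\beta_k=0$ and $\sum_k\|\pi_k\|_{80}\le C\sqrt{t-s}$. The sum $\sum_k\bar\alpha_k$ has the form considered in Lemma \ref{moments}(i). Its coefficient at $s<i_1<i_2<i_3\le t$ is at most $C\sum_{k<i_1}w_k(i_3)^{-2}\le C/(i_3-i_1)$. Hence $\sum_k\bar\alpha_k=O(\sqrt{(t-s)\log N})=O(\nu)$.

{\bf Step 3. The remainder.} It remains to show that $\sum_k\beta_k=O(\nu)$. Cut $[s,t)$ into consecutive blocks $J$ of length $a$, the last one possibly shorter, and put $\beta_J=\sum_{k\in J}\beta_k$. By (\ref{alphaA}) applied to $J$ we have $\beta_J=O(a)$. Let $\max J<n\le N$. All $u(k)$, $k\in J$, are within a factor $2$ of $u=u(\min J)$. We shall prove that
\begin{equation}\label{betaJ}
\beta_J-E_n\beta_J=O\big(a(a/u)^{3/4}\big).
\end{equation}
For $n>N$ the left hand side vanishes. Lemma \ref{moments}(ii) with $\cH_i=\cG_{s+ia}$ then gives $\sum_J\beta_J=O(a(1+(t-s)/a)^{1/2})=O(\nu)$, as required.

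Put $n'=\min(n,t)$. Up to a $\cG_n$-measurable term,
\[
\beta_k=\gamma_k+\int_{k+1}^{n'}f_k+\int_{n'}^t(f_k-\bar f_k).
\]
The last integral is $O((a/u)^{3/4})$ by (\ref{fbar}). To the other two terms we apply (\ref{jensen}). By (\ref{basic}), (\ref{loc2}) and H\"older's inequality, $\del f_k(y)=O(a\,w_k(y)^{-1}(u(k)u(y))^{-1/2})$. Therefore
\[
\int_{k+1}^{n'}\del f_k=O\Big(\frac au\Big(1+\log\frac ua\Big)\Big)=O((a/u)^{3/4}).
\]
Next, Lemma \ref{local} gives $\|z_k\|_{160}\le Ca^{3/2}/u$, and $\|Y_k(k,k+1)-W(k,k+1)\|_p\le C/a$ by (\ref{tele}) and (\ref{basic}). Using (\ref{loc1}) and (\ref{transl}) with $h=\del Y_k$ we obtain
\[
\del\gamma_k=(m_{k+1}+W(k,k+1))\wedge z_k+O(a/u).
\]
The partial sums of $m_{k+1}+W(k,k+1)$ within $J$ have $L^p$ norms at most $C\sqrt a$. Summation by parts and (\ref{loc1}) give $\sum_{k\in J}\del\gamma_k=O(a^2/u)$. This proves (\ref{betaJ}).
\end{proof}

\subsection{The third level}\label{third}

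A dyadic interval is an interval $I=[i2^j,(i+1)2^j]$ with integers $i,j\ge0$. Its left and right halves are denoted by $I_1$ and $I_2$. For $(Z,\bbZ)=(M,\bbM)$ or $(W,\bbW)$ we write $Z_I=Z(s,t)$ and $\bbZ_I=\bbZ(s,t)$ if $I=[s,t]$. Put
\[
q_I^Z=\big(\bbZ_{I_1}\otimes Z_{I_2},\ Z_{I_1}\otimes\bbZ_{I_2},\ Z_{I_1}^{\otimes2}\otimes Z_{I_2},\ |I|Z_{I_1},\ |I|Z_{I_2}\big),\qquad Z_I^{(3)}=\sum_Jq^Z_J,
\]
where the sum is over dyadic $J\subset I$ with $|J|\ge2$. These quantities will serve as iterated sums of the third order.

\begin{proposition}\label{level3}
For dyadic $I\subset[0,N]$, $\ \|M_I^{(3)}-W^{(3)}_I\|_{40}\le C\sqrt a\,|I|$.
\end{proposition}
\begin{proof}
Let $J=[s,t]$ and $d_J=q_J^M-q^W_J$. By Propositions \ref{level1} and \ref{level2}, $\|d_J\|_{40}\le C\sqrt a|J|$. Suppose that $\tilde W=W+g$ also has Brownian increments on $J$, where $g$ is Lipschitz and $\|g'(x)\|_{80}\le\lambda$. Then
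\[
\tilde\bbW(s,t)-\bbW(s,t)=\int_s^t\big(g'(x)\otimes W(x,t)+\tilde W(s,x)\otimes g'(x)\big)dx,
\]
and similarly on the halves of $J$. So $\|q_J^{\tilde W}-q^W_J\|_{40}\le C\lambda|J|^2$.

Let $h\ge1$ and $k=s-h|J|$. We have $E_kq^M_J=0$. If $k\le0$, then also $E_kq_J^W=0$. If $k>0$, take $\tilde W=Y_k$, for which $E_kq^{\tilde W}_J=0$ and $\lambda=C/(h|J|)$ by (\ref{tele}) and (\ref{basic}). Next, let $n=t+h|J|$. If $n>N$, then $d_J$ is $\cG_n$-measurable. If $n\le N$, use (\ref{jensen}) and take $\tilde W=W^*$, for which $\lambda=C\sqrt a/(h|J|)$ by (\ref{loc1}). Altogether,
\[
\|E_kd_J\|_{40}+\|d_J-E_nd_J\|_{40}\le C\sqrt a\,|J|/h.
\]
By Lemma \ref{moments}(ii) the sum of $d_J$ over all $J\subset I$ of length $2^j$ has norm at most $C(a2^j|I|)^{1/2}$. Now sum over $j$.
\end{proof}

\subsection{One Brownian motion for all horizons}

Put $N_0=0$, choose a large power of two $N_1$, and let $N_{j+1}=N_j^2$ for $j\ge1$. Apply the construction to each block $[N_{j-1},N_j]$, with independent copies of $(B,\zeta)$. The Brownian piece obtained on a block is independent of the $\sig$-algebra generated by $\cF_{N_{j-1}}$ and the earlier auxiliary variables. The earlier pieces are measurable with respect to this $\sig$-algebra. Hence the concatenation $\cW$ of all pieces is a Brownian motion. In the original coordinates it has the covariance matrix $\vs$.

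From now on $W=\cW$ and $D(n)=M(0,n)-W(n)$. The numbers $\log N_j$ grow geometrically, so Proposition \ref{sup} and the Borel--Cantelli lemma give a constant $C$ with
\begin{equation}\label{D}
\limsup_{n\to\infty}|D(n)|/\log n\le C\quad\mbox{a.s.}
\end{equation}
For the same reason $\|D(n)\|_p\le C\sqrt{\log N}$ when $n\le N$ and $N\ge2$. For dyadic $I=[s,t]$ put
\[
D_I^*=|D(s)|+|D(t)|+|I|^{-1/2}|\bbM_I-\bbW_I|+|I|^{-1}|M^{(3)}_I-W^{(3)}_I|.
\]
Then
\begin{equation}\label{Dstar}
\|D^*_I\|_{40}\le C\sqrt{\log N}\quad\mbox{for all dyadic }I\subset[0,N].
\end{equation}
Indeed, if $s>0$, then $I$ lies in one block and Propositions \ref{level2} and \ref{level3} apply. For $I=[0,2^j]$ we use repeatedly Chen's relation $\bbZ_I=\bbZ_{I_1}+\bbZ_{I_2}+Z_{I_1}\otimes Z_{I_2}$ (in $L^{80}$) and the relation $Z^{(3)}_I=Z^{(3)}_{I_1}+Z_{I_2}^{(3)}+q_I^Z$. The resulting bounds form geometric series.

\section{Continuous time case}\label{sec5}

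In the setup of Theorem \ref{thm4} put
\[
\bS(y)=\Big(\int_0^y\xi(x)dx,\ \int_{0<x<x'<y}\xi(x)\otimes\xi(x')\,dx\,dx'\Big),\qquad\bS(x,y)=\bS(x)^{-1}\star\bS(y).
\]
The elements $\bS(x,y)\in\bbG$ are bounded when $|x-y|$ is bounded. Definition \ref{adm} does not require stationarity, so we can change time before constructing the Brownian motion.

\begin{lemma}\label{flow}
The sequence $\bg'_j=\bS(j\bar\tau,(j+1)\bar\tau)$, $j\ge0$, is admissible with the parameters (\ref{param}).
\end{lemma}
\begin{proof}
Let $\tau_n=\sum_{0\le k<n}\tau\circ\vartheta^k$. The sequence $\bg_k=\bS(\tau_k,\tau_{k+1})=(\eta_k,F_k)$ is admissible by Lemma \ref{reduction}. Let $M,\bbM,\bc_k$ correspond to it. By (\ref{mix}) and Lemma \ref{gordin}, $\tau_n=\bar\tau(n+L_n)+O(1)$, where $L$ is a martingale with bounded increments and $L_0=0$. Define the stopping times $\nu_j=\min\{n\ge0:\,n+L_n\ge j\}$. Then $\varrho_j=\nu_j+L_{\nu_j}-j$ and $\tau_{\nu_j}-j\bar\tau$ are bounded. As $\tau$ is bounded away from zero, $\nu_{j+1}-\nu_j$ is bounded too. Put
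\begin{gather*}
m'_{j+1}=M(\nu_j,\nu_{j+1}),\qquad l'_{j+1}=\bbM(\nu_j,\nu_{j+1})-(L_{\nu_{j+1}}-L_{\nu_j})\Gamma,\\
\bc_j'=(0,\varrho_j\Gamma)\star\bc_{\nu_j}\star\bS(\tau_{\nu_j},j\bar\tau).
\end{gather*}
By optional stopping, $m'_j$ and $l_j'$ are bounded martingale differences for $(\cF_{\nu_j})$. The elements $(0,A)$ are central in $\bbG$, so (\ref{cohom2}) gives (\ref{cohom}) for the new sequences. Finally, by (\ref{vk}) and optional stopping,
\[
E(M(\nu_s,\nu_t)^{\otimes2}|\cF_{\nu_s})=E(\nu_t-\nu_s|\cF_{\nu_s})\vs+O(1)=(t-s)\vs+O(1).\qedhere
\]
\end{proof}

\section{Rough paths and diffusion approximation}\label{sec6}
\subsection{Euler estimates}

Fix an admissible sequence and its Brownian motion $W$. Put $\tilde b=b+\hat\sig\Gamma$. For $Z=M$ or $W$ define
\[
G^Z_I(x)=\ve\sig(x)Z_I+\ve^2\big(\hat\sig(x)\bbZ_I+|I|\tilde b(x)\big),\qquad x\in\bbR^d.
\]
Let $\Psi_I$ be the solution map over the time interval $I$ of the rough differential equation $d\Xi=\ve\sig(\Xi)d\bW+\ve^2\tilde b(\Xi)dt$, where $\bW=(W,\bbW)$. We use the following standard facts for $\sig,b\in C^3_b$ (see \cite{Da1} and \cite[Chapters 8 and 9]{FH}). The maps $\Psi_I$ are defined for almost every path $\bW$, simultaneously for all coefficients, and form a flow. Each $\Psi_I$ is the limit of the compositions of the maps $x\mapsto x+G_J^W(x)$ over partitions of $I$ with vanishing mesh. The solution coincides a.s. with that of the It\^o equation. Put
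\[
\|\bW\|_I=\sup_{s<t\in I}\Big(\frac{|I|}{t-s}\Big)^{2/5}\big(|W(s,t)|+|\bbW(s,t)|^{1/2}\big),
\]
where $s,t$ are real. The law of $|I|^{-1/2}\|\bW\|_I$ does not depend on $I$ and has a Gaussian tail \cite[Corollary 13.14]{FV}. Constants may now depend on a bound $L$ for the $C^3$ norms of $\sig$ and $b$.

By Chen's relation, for any $x,y,z\in\bbR^d$,
\begin{equation}\label{split}
z-x-G_I^Z(x)=(y-x-G^Z_{I_1}(x))+(z-y-G^Z_{I_2}(y))+\cK^Z_I(x,y),
\end{equation}
where $\cK_I^Z(x,y)=G^Z_{I_2}(y)-G^Z_{I_2}(x)-\ve^2\hat\sig(x)(Z_{I_1}\otimes Z_{I_2})$. The next estimate goes back to \cite{Da1}. We recall its proof, which will be used again.

\begin{lemma}\label{davie}
There is $\om_0>0$ such that, if $\ve(\|\bW\|_I+|I|^{1/2})\le\om\le\om_0$, then $R_I=\Psi_I-\mathrm{id}-G_I^W$ satisfies $\sup|R_I|+\Lip R_I\le C\om^3$. In particular, $\Lip(\Psi_I-\mathrm{id})\le C\om$.
\end{lemma}
\begin{proof}
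Bisect $I$ a fixed number of times and replace $\Psi$ by the Euler scheme on the resulting partition, so that $R_J=0$ on its elements. For the intervals $J$ arising in the bisections put $\om_J=\om(|J|/|I|)^{2/5}$. Suppose that $\|R_{J_i}\|_{C^1}\le C_0\om_{J_i}^3$ for $i=1,2$, where $C_0\om_0\le1$. Taylor's formula gives $\|\cK^W_J(\cdot,\Psi_{J_1}(\cdot))\|_{C^1}\le C\om_J^3$. By (\ref{split}),
\[
\|R_J\|_{C^1}\le\big((1+C\om_0)2^{-1/5}C_0+C\big)\om_J^3\le C_0\om^3_J
\]
if $C_0$ is large and $\om_0$ is small. Conclude by induction and let the mesh tend to zero.
\end{proof}

\subsection{Almost sure bounds}

Let $N=2^j$ and $\ve=N^{-1/2}$. For dyadic $I\subset[0,N]$ put
\[
\ell=|I|/N,\qquad\mu=(\log N)^{3/5},\qquad\om_I=\ell^{2/5},\qquad h_I=\ve\mu\ell^{-1/20}.
\]
With probability one, for all large $j$ and all such $I$,
\begin{gather}
\ve D_I^*\le h_I,\qquad\|\bW\|_I\le C(|I|\log(j/\ell))^{1/2},\label{as1}\\
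\sum_{k<N}(1+\|\bW\|_{[k,k+1]})^3\le CN,\qquad\sup_{J\subset[0,N]}\Lip\Psi_J\le(\log N)^{1/20},\label{as2}
\end{gather}
the last bound being uniform over coefficients with $C^3$ norms at most $L$.

Indeed, by (\ref{Dstar}) the first bound fails for some $I$ with probability at most $C\sum_\ell\ell^{-1}\ell^2(\log N)^{-4}\le Cj^{-4}$, which is summable. The second follows from the Gaussian tail and the third from the law of large numbers. For the fourth we count the intervals on which Lemma \ref{davie} applies, in the spirit of \cite{CLL}. Cut $[0,N]$ into $R=[(\log j)^{3/5}]$ equal intervals $J^i$ and put $\zeta_i=|J^i|^{-1/2}\|\bW\|_{J^i}$. These variables are independent with Gaussian tails, so a.s. $\sum_i\zeta_i^2\le C\log j$ for large $j$. Each $J^i$ can be cut into at most $C(1+(R^{-1/2}\zeta_i)^{5/2})$ intervals to which, and to whose subintervals, Lemma \ref{davie} applies. Their total number is at most $CR+C(R^{-1}\log j)^{5/4}\le C(\log j)^{3/5}$. Hence $\Lip\Psi_J\le\exp(C(\log j)^{3/5})$, which suffices.

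\subsection{Comparison of the slow motion with the diffusion}

For $\bg=(v,A)\in\bbG$ put $\cE_\bg(x)=x+\ve\sig(x)v+\ve^2\hat\sig(x)A$.

\begin{proposition}\label{compare}
With probability one the following holds for every $L$ and all large $N=2^j$, with $\ve=N^{-1/2}$. If $\|\sig\|_{C^3},\|b\|_{C^3}\le L$ and
\begin{equation}\label{pseudo}
|x_{k+1}-\cE_{\bg_k}(x_k)-\ve^2b(x_k)|\le L\ve^3,\qquad0\le k<N,
\end{equation}
then for all real $t\in[0,N]$ and $n=[t]$,
\[
|x_n-\Psi_{[0,t]}(x_0)-\ve\sig(x_n)D(n)|\le C\ve(\log N)^{7/10}.
\]
\end{proposition}
\begin{proof}
The argument is deterministic, given (\ref{as1}) and (\ref{as2}).

{\bf Step 1.} On bounded subsets of $\bbG$ we have $\cE_{\bg'}\circ\cE_\bg=\cE_{\bg\star\bg'}+O(\ve^3)$. By (\ref{cohom}) the points $y_k=\cE_{\bc_k^{-1}}(x_k)=x_k+O(\ve)$ therefore satisfy
\[
y_{k+1}=y_k+G^M_{[k,k+1]}(y_k)+O(\ve^3).
\]
Let $\ell_0$ be a power of two within a factor $2$ of $(\log N)^{-1/20}$. We consider only dyadic $I=[s,t]\subset[0,N]$ with $\ell\le\ell_0$, and write $h=h_I$, $\om=\om_I$. For large $N$ we have $h\le\om$ and, by (\ref{as1}), $\ve(\|\bW\|_I+|I|^{1/2})\le\om$ and
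\begin{equation}\label{close}
\ve|M_I-W_I|\le h,\qquad\ve^2|\bbM_I-\bbW_I|\le h\om,\qquad\ve^3|M_I^{(3)}-W_I^{(3)}|\le h\om^2.
\end{equation}
Put $R_I^M=y_t-y_s-G^M_I(y_s)$. The induction in Lemma \ref{davie}, without derivatives and starting from unit intervals, gives $|R^M_I|\le C\om^3$.

{\bf Step 2.} We isolate the cubic part of $\cK_I^Z(x,y)$ for $|I|\ge2$. Write
\begin{gather*}
U=\ve\sig(\cdot)Z_{I_2},\qquad V=G^Z_{I_2}-U,\\
A=\ve\sig(x)Z_{I_1},\qquad B=y-x-A,\qquad R=y-x-G^Z_{I_1}(x).
\end{gather*}
There is a bounded Lipschitz field $g$ of linear maps, determined by $\sig$ and $\tilde b$, such that
\[
\nabla U(x)(B-R)+\tfrac12\nabla^2U(x)A^{\otimes2}+\nabla V(x)A=\ve^3g(x)q^Z_I.
\]
With $x_\theta=x+\theta(A+B)$, Taylor's formula gives for $\tilde\cK^Z_I=\cK^Z_I-\ve^3g(x)q^Z_I$
\begin{align*}
\tilde\cK_I^Z(x,y)=\nabla U(x)R&+\int_0^1(1-\theta)\big(\nabla^2U(x_\theta)(A+B)^{\otimes2}-\nabla^2U(x)A^{\otimes2}\big)d\theta\\
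&+\int_0^1\big(\nabla V(x_\theta)(A+B)-\nabla V(x)A\big)d\theta.
\end{align*}
Consider the region where $\|U\|_{C^3},|A|\le C\om$, $\ \|V\|_{C^2},|B|\le C\om^2$ and $|R|\le C\om^3$. There the right hand side is Lipschitz with the constant $C\om^3$ in $(U,A)$, $C\om^2$ in $(V,B)$ and $C\om$ in $R$.

{\bf Step 3.} Put
\[
e_I=R^M_I-R_I(y_s)-\ve^3g(y_s)(M_I^{(3)}-W_I^{(3)}).
\]
For $|I|\ge2$ let $x=y_s$, $y=y_{(s+t)/2}$ and $y'=\Psi_{I_1}(x)$. Then $|y-y'|\le Ch+|e_{I_1}|$. Applying (\ref{split}) to $M$ and to $W$ we obtain
\begin{align*}
e_I=e_{I_1}+e_{I_2}&+\ve^3(g(y)-g(x))(M^{(3)}_{I_2}-W^{(3)}_{I_2})\\
&+\big(R_{I_2}(y)-R_{I_2}(y')\big)+\big(\tilde\cK^M_I(x,y)-\tilde\cK^W_I(x,y')\big).
\end{align*}
The arguments $(U,A,V,B,R)$ of both terms in the last bracket lie in the region of Step 2. By (\ref{close}) they differ by at most $Ch$ in $(U,A)$, by $Ch\om+|e_{I_1}|$ in $(V,B)$ and by $Ch\om^2+|e_{I_1}|$ in $R$. Using also Lemma \ref{davie} we get
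\[
|e_I|\le(1+C\om)(|e_{I_1}|+|e_{I_2}|)+Ch\om^3.
\]
The product of the factors $1+C\om$ over dyadic scales is bounded, and $h\om^3=\ve\mu\ell^{23/20}$ with $23/20>1$. We iterate down to unit intervals, where the third level vanishes and Lemma \ref{davie} applies. This gives
\begin{equation}\label{eI}
|e_I|\le Ch\om^3+C\ve^3\sum_{s\le k<t}(1+\|\bW\|_{[k,k+1]})^3.
\end{equation}

{\bf Step 4.} By (\ref{close}) and the definition of $e_I$,
\[
y_t-\Psi_I(y_s)=\ve\sig(y_s)(D(t)-D(s))+O(h\om+|e_I|).
\]
Put $\bar y_k=y_k-\ve\sig(y_k)D(k)$. We have $\ve|D(s)|,\ve|D(t)|\le h$, $|y_t-y_s|\le C\om$ and $\Lip(\Psi_I-\mathrm{id})\le C\om$. Hence
\[
|\bar y_t-\Psi_I(\bar y_s)|\le C(h\om+|e_I|),\qquad h\om=\ve\mu\ell^{7/20}.
\]
Any $[0,n]\subset[0,N]$ is a union of at most $1/\ell_0$ dyadic intervals of length $\ell_0N$, followed by shorter dyadic intervals of distinct lengths. Transport the error made on each of them to the time $n$ by the flow. By (\ref{as2}) and (\ref{eI}),
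\[
|\bar y_n-\Psi_{[0,n]}(x_0)|\le C(\log N)^{1/20}(\ve+\ve\mu/\ell_0+\ve^3N)\le C\ve(\log N)^{7/10}.
\]
Finally, $\bar y_n=x_n-\ve\sig(x_n)D(n)+O(\ve)$, and during a unit of time the diffusion moves by at most $C\ve\sqrt{\log N}$, by (\ref{as1}) and Lemma \ref{davie}.
\end{proof}

\subsection{Proofs of the upper bounds}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{reduction} the sequence $\bg_k=(\xi(k),0)$ is admissible. Let $N'$ be the least power of two exceeding $N\max(T,1)$, and put $\lambda=(N'/N)^{1/2}$, which is bounded. The points $x_k=X_N(k/N)$ satisfy (\ref{pseudo}) with $N'$, $\lambda\sig$ and $\lambda^2b$ in place of $N$, $\sig$ and $b$. For these data $\Xi_N(t)=\Psi_{[0,Nt]}(x_0)$. By (\ref{cohom2}) and (\ref{as1}),
\[
S_N(t)-W_N(t)=N^{-1/2}\big(D([Nt])+O(\sqrt{\log N})\big).
\]
So Proposition \ref{compare} gives (\ref{refined}), and (\ref{main}) follows from (\ref{D}).
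\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The bound (\ref{kmt}) follows from (\ref{cohom2}) and (\ref{D}). Let $n\le N=2^j$. By (\ref{cohom2}),
\[
\sum_{0\le k<l<n}\xi(k)\otimes\xi(l)=\bbM(0,n)+n\Gamma+O(1+|M(0,n)|).
\]
Split $[0,n]$ into dyadic intervals $I=[s,t]$ of distinct lengths. Chen's relation and summation by parts give
\[
\bbM(0,n)-\bbW(0,n)=W(n)\otimes D(n)+\sum_I\big(\bbM_I-\bbW_I+D(s)\otimes M_I-W_I\otimes D(t)\big).
\]
By (\ref{as1}) the sum is $O(\mu\sqrt{N\log j})$, and by (\ref{D}) the first term is $O(\log N\sqrt{N\log j})$. Between $n$ and $n+1$ the process $\bbW(0,\cdot)$ changes by $O(\sqrt{N\log j\log N})$. Rescaling gives (\ref{iter}).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm4}]
Expand the solution of (\ref{ode}) to the second order over a time interval of length $\ve^2\bar\tau$. This shows that $x_k=X^\ve(\ve^2\bar\tau k)$ satisfies (\ref{pseudo}) with the sequence $\bg_k'$ of Lemma \ref{flow} and with $\bar\tau b$ in place of $b$. During such an interval $X^\ve$ moves by $O(\ve)$. Now repeat the proof of Theorem \ref{thm1} with the real number $\ve^{-2}$ in place of $N$. Proposition \ref{compare} is uniform in the coefficients, so one exceptional set serves all $\ve$.
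\end{proof}

\section{Lower bounds}\label{sec7}

We compare increments over windows of logarithmic length, as in the Erd\H os--R\'enyi law \cite{ER}.

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose a unit vector $v$ and $s>0$ with $s^2=\langle v,\sig(x_0)\vs\sig(x_0)^*v\rangle$. Fix $\gamma>0$ and put $h=\gamma N^{-1}\log N$, $R=[N^{1/3}]$ and $t_i=ih$. For large $N$ we have $t_R\le N^{-1/2}$ and, since $\xi$, $\sig$ and $b$ are bounded,
\begin{equation}\label{slow}
|X_N(t_i,t_{i+1})|\le C_1\gamma N^{-1/2}\log N,
\end{equation}
where $C_1$ does not depend on $\gamma$. By the Burkholder--Davis--Gundy inequality, for $i<R$,
\[
\|\Xi_N(t_i,t_{i+1})-\sig(x_0)W_N(t_i,t_{i+1})\|_8\le C(h+h^{1/2}N^{-1/4}).
\]
So one of these $R$ differences exceeds $N^{-1/2}$ with probability at most $CN^{-5/3}\log^4N$. The variables $\langle v,\sig(x_0)W_N(t_i,t_{i+1})\rangle$ are independent with the law $N(0,s^2h)$. For large $N$ all of them are less than $\frac12s\sqrt{h\log N}$ with probability at most $(1-N^{-1/4})^R$. Both probabilities are summable in $N$. By the Borel--Cantelli lemma and (\ref{slow}), a.s. for large $N$,
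\[
2\sup_{0\le t\le T}|X_N(t)-\Xi_N(t)|\ge\big(\tfrac12s\sqrt\gamma-C_1\gamma\big)N^{-1/2}\log N-N^{-1/2}.
\]
The coefficient in brackets is positive for small $\gamma$.
\end{proof}

The only property of $X_N$ used here is (\ref{slow}). It holds also for $X^\ve(\bar\tau\,\cdot)$ with $\ve=N^{-1/2}$, and this completes the proof of Theorem \ref{thm4}.

\end{document}
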